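\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\tr}{tr}

\title{Infinitely Many Hypersurfaces with Nowhere Vanishing\\ Prescribed Mean Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

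\begin{document}
\maketitle

\begin{abstract}
\noindent Let $(M^{n+1},g)$, $3\le n+1\le 7$, be closed, or compact with strictly stable minimal boundary. We prove that every smooth function without zeros in the interior of $M$ is the mean curvature of infinitely many closed, connected, embedded hypersurfaces. The metric need not be generic and the function need not be small. In particular, every closed manifold in these dimensions contains infinitely many embedded hypersurfaces of each constant mean curvature $c>0$, which proves the Twin Bubble Conjecture. The hypersurfaces are doublings of a minimal hypersurface, with necks placed at a critical point of bounded Morse index of a perturbed Coulomb energy.
\end{abstract}

\tableofcontents

\section{Introduction}

A closed Riemannian manifold $(M^{n+1},g)$ with $3\le n+1\le 7$ contains infinitely many closed embedded minimal hypersurfaces. This is Song's solution \cite{SongYau} of Yau's conjecture, which followed work of Marques--Neves \cite{MN} and Irie--Marques--Neves \cite{IMN}. We study the same question for nonzero mean curvature.

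Given $h\in C^\infty(M)$, call a two-sided hypersurface an \emph{$h$-PMC} if its mean curvature with respect to some unit normal is $h$, and a \emph{$c$-CMC} if $h\equiv c$. Such hypersurfaces arise as boundaries of critical points of
\[
\mc A^h(\Omega)=|\p\Omega|-\int_\Omega h .
\]
Unlike area, $\mc A^h$ is not invariant under taking complements, so the topology behind the minimal case is not available. Nevertheless the following is expected.

\begin{conjecture}[Gaspar--Marx-Kuo \cite{GM}]\label{conj:PMC}
Every $h\in C^\infty(M)$ admits infinitely many $h$-PMCs.
\end{conjecture}

For constant $h$, even the following much weaker statement has been open; see \cite{MZ,Talipov} for recent accounts.

\begin{conjecture}[Twin Bubble Conjecture, Zhou \cite{ZhouICM}]\label{conj:twin}
A closed manifold with $3\le n+1\le 7$ contains at least two closed $c$-CMCs for every $c>0$.
\end{conjecture}

Zhou--Zhu \cite{ZZ1,ZZ2} obtained one almost embedded solution for every constant and for generic $h$. Further solutions are known when $c$ is small, by Dey \cite{Dey}, or large, by Pacard--Xu \cite{PX}. In both cases the number obtained for a given $c$ is finite. For generic metrics, Mazurowski--Zhou \cite{MZ} showed that there are either infinitely many $c$-CMCs or infinitely many half-volume CMCs of smaller mean curvature. In dimension three, Gaia--Li \cite{GL} found a branched immersed solution of controlled genus for almost every $c$. The only result we know that gives infinitely many solutions for a fixed $h\not\equiv0$ on a general class of manifolds is the following.

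\begin{theorem}[Gaspar--Marx-Kuo \cite{GM}]\label{thm:GM}
Let $M^{n+1}$, $3\le n+1\le7$, be compact with nonempty, strictly stable minimal boundary, and let $\Sigma_1$ be a boundary component of largest area. Suppose that
\[
\|h\|_{L^1}<\tfrac12|\Sigma_1|,\qquad h=\p_\nu h=0\ \text{ on }\p M,\qquad \int_Mh>0,
\]
and that $h$ satisfies one of the Zhou--Zhu conditions on its zero set in the interior. Then $M$ contains infinitely many closed, almost embedded $h$-PMCs.
\end{theorem}

Theorem \ref{thm:GM} applies to a closed manifold after cutting along a strictly stable minimal hypersurface. It never applies to a nonzero constant.

\subsection{Main Results}

Let $\Sigma$ be a closed connected embedded hypersurface. A \emph{doubling of $\Sigma$ with $N$ necks} is a smooth, closed, embedded hypersurface which bounds a domain in a tubular neighborhood of $\Sigma$ and has the following form. It is a two-sheeted graph outside $N$ disjoint balls of $\Sigma$, and over each ball the two sheets are joined by a copy of $S^{n-1}\times[-1,1]$. A doubling is connected and its first Betti number is at least $N-1$.

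\begin{theorem}\label{thm:main}
Let $(M^{n+1},g)$, $3\le n+1\le7$, be compact and connected, with boundary either empty or a strictly stable minimal hypersurface. Let $h\in C^\infty(M)$ have no zeros in $\Int M$. Then for every sufficiently large $N$ there is an $h$-PMC $Y_N\subset\Int M$ which is a doubling with $N$ necks. In particular, there are infinitely many pairwise non-homeomorphic, closed, connected, embedded $h$-PMCs. A subsequence of the $Y_N$ converges as varifolds to twice a closed embedded minimal hypersurface in $\Int M$.
\end{theorem}

\begin{corollary}\label{cor:CMC}
For every $c>0$, every closed Riemannian manifold of dimension $3\le n+1\le7$ contains infinitely many closed, connected, embedded $c$-CMCs of uniformly bounded area. In particular, Conjecture \ref{conj:twin} holds.
\end{corollary}

Near a nondegenerate minimal hypersurface the construction is local and works in all dimensions.

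\begin{theorem}\label{thm:nondeg}
Let $\Sigma^n$, $n\ge2$, be a closed, connected, embedded minimal hypersurface without nonzero Jacobi fields in any Riemannian manifold. Let $h$ be a smooth function with no zeros on $\Sigma$. Then for every sufficiently large $N$ there is an $h$-PMC $Y_N$ which is a doubling of $\Sigma$ with $N$ necks, and $Y_N\to2\Sigma$ as varifolds.
\end{theorem}

\begin{remark}
For functions without interior zeros, Theorem \ref{thm:main} removes from Theorem \ref{thm:GM} the $L^1$ bound, both boundary conditions on $h$, and the need for a stable hypersurface. It also improves almost embedded to embedded. Theorem \ref{thm:nondeg} allows $h$ to change sign away from $\Sigma$.

We do not prove Conjecture \ref{conj:PMC} for all $h$ with zeros. Theorem \ref{thm:GM} covers some such functions that our results do not, and its solutions have area tending to infinity.
\end{remark}

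\subsection{Main Ideas}

Assume $h>0$, and consider two sheets at heights $\pm u$ over a minimal hypersurface, joined by catenoidal necks at points $p_1,\dots,p_N$. To leading order,
\[
-\Delta u=h-\sum_i m_i\delta_{p_i},
\]
where $m_i$ is the flux of the $i$-th neck. The mean curvature pushes the sheets apart and the necks hold them together. If the necks are spread with density proportional to $h$, then $u\to0$ as $N\to\infty$, however large $h$ is. The small parameter is therefore $1/N$, and the necks interact like charges in the neutralizing background $h$.

Doubling is due to Kapouleas; see \cite{KY,KM}. Ritor\'e \cite{Ritore} constructed periodic CMC doublings of a plane. CMC doublings with \emph{small} mean curvature were obtained by Butscher--Pacard \cite{BP}, Pacard--Sun \cite{PS} and Mazurowski \cite{Maz}. The closest work in method is that of Chu--Stern \cite{CS}. They produce minimal doublings of index one surfaces in generic three-manifolds by placing the necks at minimizers of a Coulomb-type energy, and they perturb the metric to make these minimizers nondegenerate. We also place the necks variationally, but we keep the metric fixed. This takes three steps.

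\begin{itemize}
\item We show that approximate equilibria of the Coulomb energy with \emph{bounded Morse index} are evenly distributed. For minimizers, separation of points goes back to Lieb; see \cite{Lewin,RNS}. Minimizers are not enough here, because a degenerate minimal hypersurface leads to a saddle point problem. We use instead that the Coulomb kernel is harmonic, as in Earnshaw's theorem, together with a stress tensor argument in the spirit of Sandier--Serfaty \cite{SS}.

\item We reduce $\mc A^h$ to the Coulomb energy plus a small error. Local cutoffs extend the error to \emph{all} configurations, including those where gluing is impossible. Morse theory gives a critical point of bounded index, and the first step shows that the cutoffs are inactive there.

\item We find, in every metric, a compact family of minimal hypersurfaces that persists under perturbation. The arguments with foliations and cores follow ideas of Song \cite{SongYau,SongDich} and Mazet--Rosenberg \cite{MR}. To avoid degenerate stable hypersurfaces that do not persist, we use invariant sets of a gradient flow, as in Liu--Sun \cite{LS}, for the Allen--Cahn energy.
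\end{itemize}

\subsection{Paper Organization}

\begin{enumerate}
\item \S\ref{sec:background} records the results we cite, defines essential families, and states the general doubling result, Theorem \ref{thm:doubling}. Theorem \ref{thm:nondeg} is a special case.
\item \S\ref{sec:doubling} proves Theorem \ref{thm:doubling}.
\item \S\ref{sec:metrics} constructs an essential family in any metric, which gives Theorem \ref{thm:main} and Corollary \ref{cor:CMC}.
\item The appendix, \S\ref{sec:appendix}, proves two linear lemmas.
\end{enumerate}

\section{Background}\label{sec:background}

Mean curvature is the divergence of the unit normal, which points outward on boundaries. The Jacobi operator is $J=\Delta+q$, where $q=|\mathrm{II}|^2+\mathrm{Ric}(\nu,\nu)$. On a one-sided hypersurface it acts on sections of the normal bundle. We fix an even smooth cutoff $\zeta:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$.

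\subsection{Compactness theorems}

The results of this subsection assume $3\le n+1\le7$ and are used only in \S\ref{sec:metrics}.

\begin{theorem}[Schoen--Simon \cite{SchS}, Sharp \cite{Sharp}]\label{thm:sharp}
Consider closed, connected, embedded minimal hypersurfaces in a compact region, with bounded area and index at most $I$. A subsequence converges, as varifolds and in Hausdorff distance, to a multiple of a closed, connected, embedded minimal hypersurface $\Sigma$ of index at most $I$. If $\Sigma$ is two-sided, and either $I=0$ or $\Sigma$ is unstable, then the convergence is smooth with multiplicity one.
\end{theorem}

Let $V(u)=\frac14(1-u^2)^2$ for $|u|\le2$, extended evenly and smoothly with $V''$ positive and bounded for $|u|\ge2$. Put $\mathbb H(s)=\tanh(s/\sqrt2)$ and
\[
E_\eps(u)=\Big(\int_\R\mathbb H'^2\Big)^{-1}\int\Big(\frac\eps2|\nabla u|^2+\frac{V(u)}\eps\Big).
\]

\begin{theorem}[\cite{HT,TW,Guaraco,Gaspar}]\label{thm:AC}
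Let $u_\eps$, $\eps\to0$, be critical points of $E_\eps$ on a compact manifold, with $|u_\eps|\le1$, $E_\eps(u_\eps)\le c+o(1)$ and index at most one. Suppose $|u_\eps|\to1$ uniformly near the boundary, if there is one. Then there is a possibly empty, closed, embedded minimal hypersurface $S$, of area at most $c$ and index at most one, such that along a subsequence $|u_\eps|\to1$ locally uniformly exactly on the complement of $S$.
\end{theorem}

These results are usually stated on closed manifolds. Their proofs are local near $S$, so a boundary as above plays no role.

\subsection{Essential families}

Fix $k\ge0$ and $\phi\in C^\infty(M;\R^k)$, and put $\Phi(\Sigma)=\int_\Sigma\phi$. For $z,a\in\R^k$ and a closed connected embedded hypersurface $\Sigma\subset\Int M$, define
\[
\mc B_z(\Sigma,a)=|\Sigma|+a\cdot(\Phi(\Sigma)-z)-\tfrac12|a|^2 .
\]
Maximizing over $a$ gives the penalized area $|\Sigma|+\frac12|\Phi(\Sigma)-z|^2$, which has the same critical points and the same nullity.

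\begin{definition}
A \emph{regular family} is a smooth family $(\Sigma_z,a_z)$ of nondegenerate critical points of $\mc B_z$ with $|a_z\cdot\phi|<\frac12$, where $z$ ranges over an open subset of $\R^k$. Put $f(z)=\mc B_z(\Sigma_z,a_z)$. The family is \emph{essential} on a compact set $Z$ of parameters if
\[
\min_Zf<\min_{\p Z}f\qquad\text{or}\qquad\max_Zf>\max_{\p Z}f .
\]
For $k=0$, an essential family means a nondegenerate minimal hypersurface.
\end{definition}

Every regular family satisfies
\begin{equation}\label{eq:family}
f(z)=|\Sigma_z|+\tfrac12|a_z|^2,\qquad \nabla f=-a_z=z-\Phi(\Sigma_z),\qquad (1+a_z\cdot\phi)H_{\Sigma_z}=-a_z\cdot\p_\nu\phi .
\end{equation}

\begin{lemma}\label{lem:family}
Let $\mc K$ be a smoothly compact set of closed, connected, embedded minimal hypersurfaces in $\Int M$, all of the same index. There is $\phi$ such that $\Phi$ is injective on $\mc K$ and $d\Phi$ is injective on the Jacobi fields of each member. After any such $\phi$ is multiplied by a small constant, there is a regular family on a neighborhood of $\Phi(\mc K)$ with $\Sigma_{\Phi(\Sigma)}=\Sigma$ for every minimal $\Sigma$ smoothly close to $\mc K$.
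\end{lemma}

\begin{proof}
At a minimal $\Sigma$ we have $d\Phi(v)=\int_\Sigma v\,\p_\nu\phi$, so finitely many functions make $d\Phi$ injective on Jacobi fields. This persists near $\Sigma$ in $\mc K$. It also makes $\Phi$ injective near $\Sigma$ in $\mc K$, because normalized differences of minimal hypersurfaces converging to $\Sigma$ subconverge to a nonzero Jacobi field. Cover $\mc K$ by finitely many such neighborhoods, and add finitely many functions to separate the remaining pairs.

For $z=\Phi(\Sigma)$, the Hessian of the penalized area at $\Sigma$ is $-\int vJv+|d\Phi(v)|^2$. It is positive definite on the orthogonal complement of the negative eigenspace of $-J$. The negative eigenvalues are bounded away from zero on $\mc K$, so it is negative definite on that eigenspace once $\phi$ is small. Hence it is nondegenerate. The implicit function theorem gives locally unique families. They agree on overlaps near $\Phi(\mc K)$, since $\Phi|_{\mc K}$ is a homeomorphism onto its image.
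\end{proof}

\begin{theorem}\label{thm:doubling}
Let $n\ge2$. Suppose a regular family is essential on $Z$, and $h>0$ on $\Sigma_z$ for all $z\in Z$. Then for every sufficiently large $N$ there are $z_N\in Z$ and a doubling $Y_N$ of $\Sigma_{z_N}$ with $N$ necks and mean curvature $h$. If $z_N\to z$ along a subsequence, then $\Sigma_z$ is minimal and $Y_N\to2\Sigma_z$ as varifolds along it.
\end{theorem}

Reversing the normal replaces $h$ by $-h$. Thus Theorem \ref{thm:nondeg} is the case $k=0$.

\section{Proof of Theorem \ref{thm:doubling}}\label{sec:doubling}

We look for a critical point of
\begin{equation}\label{eq:F}
\mc F(z,\Omega,a)=\frac12\int_{\p\Omega}(1+a\cdot\phi)-\frac12\int_\Omega h-a\cdot z-\frac12|a|^2 .
\end{equation}
At such a point $a=0$, and $\p\Omega$ is an $h$-PMC.

For each $z\in Z$ we work in the metric $g_z=(1+a_z\cdot\phi)^{2/n}g$, for which $\Sigma=\Sigma_z$ is minimal. We replace $h$ by $h\,dV_g/dV_{g_z}$ and $\phi$ by $\phi/(1+a_z\cdot\phi)$, keep their names, and write $a=a_z+\alpha$. Let $(x,t)$ be Fermi coordinates about $\Sigma$. If $\Sigma$ is one-sided, quantities odd in $t$ are sections of the normal bundle. For $D\subset\Sigma$ put
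\[
\mc X(\Omega,\alpha;D)=\frac12\int_{\p\Omega\cap\{x\in D\}}(1+\alpha\cdot\phi)-\frac12\int_{\Omega\cap\{x\in D\}}h-\int_D(1+\alpha\cdot\phi).
\]
Then $\mc F=f(z)-\frac12|\alpha|^2+\mc X(\Omega,\alpha;\Sigma)$. All estimates below are uniform in $z\in Z$.

We use the scales
\[
d=N^{-1/n},\qquad \tau_0=d^{n/(n-1)},\qquad \theta=\sqrt{d\tau_0},\qquad
\ell=\begin{cases}\tau_0\log(1/d),&n=2,\\ \tau_0,&n\ge3.\end{cases}
\]
The necks will have spacing about $d$, waist about $\tau_0$ and height about $\ell$. Note that $d^2\le\tau_0\le\ell\ll\theta\ll d$ and $d^2=o(\ell)$. We write $X\lesssim Y$, or $X=O_*(Y)$, if $|X|\le C_\beta d^{-\beta}Y$ for every $\beta>0$. The symbol $\asymp$ means comparable up to constants.

Let $\Gamma(r)$ be the fundamental solution of $-\Delta$ on $\R^n$, with $\Gamma(r)=-\frac1{2\pi}\log r$ for $n=2$. Let $G$ be the Green function of $-\Delta+1$ on $\Sigma$. With $r=\dist(x,x')$, the standard parametrix gives
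\begin{equation}\label{eq:green}
\big|\nabla^j\big(G(x,x')-\Gamma(r)\big)\big|\le C_j(1+r^{3-n-j}).
\end{equation}

The upper half of the catenoid of waist $\tau$ is the graph of
\[
y_\tau(r)=\tau\int_1^{r/\tau}(s^{2n-2}-1)^{-1/2}\,ds ,
\]
and its flux is $m=|S^{n-1}|\tau^{n-1}$. If $m=\mu d^n$ with $\mu\asymp1$, and $r\asymp d$, then
\begin{equation}\label{eq:height}
y_\tau(r)=\ell\,\big(e'(\mu)+o(1)\big),\qquad\text{where }\ e'(\mu)=c_n\mu^{1/(n-1)},\quad e(0)=0 .
\end{equation}
Here $c_n>0$ depends only on $n$, and $c_2=1/(2\pi)$. The convergence is smooth in $\mu$.

\subsection{Coulomb equilibria of bounded index}\label{sec:coulomb}

Given $K>1$, fix a smooth convex function $b:(\frac1{2K},2K)\to[0,\infty)$ which vanishes on $[\frac1K,K]$ and tends to infinity at both ends. Let $\mc C_z$ be the space of \emph{configurations} $(p,\mu)$, consisting of distinct points $p_1,\dots,p_N\in\Sigma$ and numbers $\mu_i\in(\frac1{2K},2K)$. Put $m_i=d^n\mu_i$ and $U=(-\Delta+1)^{-1}h$, and define
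\begin{gather*}
u_{p,m}=U-\sum_jm_jG(\cdot,p_j),\qquad u_i=u_{p,m}+m_iG(\cdot,p_i),\\
\bar u=u_{p,m}+\sum_jm_j\,\zeta\Big(\frac{\dist(\cdot,p_j)}d\Big)\big(G(\cdot,p_j)-\Gamma(d)\big).
\end{gather*}
Thus $\bar u$ is the potential with its singularities smoothed at scale $d$. The Coulomb energy is
\begin{equation}\label{eq:WC}
W_C=\frac12\sum_{i\ne j}m_im_jG(p_i,p_j)-\sum_im_iU(p_i)+\frac12\int_\Sigma hU=\frac12\int_\Sigma hu_{p,m}-\frac12\sum_im_iu_i(p_i),
\end{equation}
and our model energy is
\[
W_0=W_C+\sum_i\Big(\tfrac12m_i^2\Gamma(d)+d^n\ell\,(e+b)(\mu_i)\Big).
\]
A smooth function $E$ on $\mc C_z$ is an \emph{$\eta$-error} if, for all $i,j$,
\[
|\nabla_{p_i}E|+|\p_{\mu_i}E|\le\eta\,d^n\ell,\qquad|\nabla_{p_i}\nabla_{p_j}E|\le\eta\,d^n .
\]

\begin{proposition}\label{prop:coulomb}
There are $K,C_1>1$ and $\eta_0>0$ such that the following holds for all large $N$ and all $z\in Z$. If $E$ is an $\eta_0$-error and $(p,\mu)$ is a critical point of $W_0+E$ of index at most $k$, then
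\[
\tfrac1K<\mu_i<K,\qquad\dist(p_i,p_j)\ge d/C_1\quad(i\ne j),\qquad|\nabla\bar u|\le C_1d,\qquad|\bar u|+|W_0|\le C_1\ell,
\]
and the balls $B_{C_1d}(p_i)$ cover $\Sigma$.
\end{proposition}

\begin{proof}
Write $\bar h=\int_\Sigma h$, and take $K$ with $2/K<\bar h<K/2$ for all $z$. A second condition on $K$ appears in Step 5. Consider a sequence of such critical points, with $N\to\infty$, with $\eta$-errors where $\eta\to0$, and with $z$ convergent. It suffices to prove the conclusions along a subsequence, with some constant. Constants $C$ may depend on $K$ and on the sequence. Constants $C_0$ depend on neither.

Divide lengths by $d$, potentials by $d^2$ and energies by $d^{n+2}$, keeping the same names, and write $u=u_{p,m}$. Put $\Lambda=\ell/d^2$, so that $\Lambda\to\infty$ and $d\Lambda\to0$. Then $\nabla h=O(d)$ and $\Delta u=\sum\mu_j\delta_{p_j}-h+d^2u$. Criticality reads
\begin{align}
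\nabla u_i(p_i)&=o(d\Lambda),\label{eq:force}\\
u_i(p_i)-\mu_id^{n-2}\Gamma(d)&=\Lambda\big((e+b)'(\mu_i)+o(1)\big).\label{eq:charge}
\end{align}
Let $r$ be the least distance between two of the points.

\medskip\noindent\emph{Step 0: close pairs.} Suppose that balls of radius $R\le1$ contain boundedly many points. Suppose also that, at each $p_i$, the background and the charges at distance at least $R$ contribute at most $\kappa$ to $|\nabla u_i|$, where $\kappa\ge R^{1-n}$. Then $r^{1-n}\le C\kappa$.

If not, magnify by $1/r$ about a closest pair and multiply \eqref{eq:force} by $r^{n-1}$. The limit is a finite set of at least two positive charges in $\R^n$, and the Coulomb force on each of them vanishes. This is impossible at a vertex of their convex hull.

\medskip\noindent\emph{Step 1: unit balls contain boundedly many points.} Let $M_0=M_0(n,k)$ be given by Lemma \ref{lem:earnshaw}. Let $R$ be the smaller of $1$ and the least radius of a closed ball containing $M_0$ points. A ball of radius $s\ge R$ contains at most $\min\{C(s/R)^n,d^{-n}\}$ points. So Step 0 applies with $\kappa=CR^{1-n}/d$, and
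\begin{equation}\label{eq:crude}
\sum_{j\ne i}\dist(p_i,p_j)^{1-n}\le CR^{1-n}/d\qquad\text{for all }i .
\end{equation}
Suppose $R\to0$. Restrict the Hessian to the positions of $M_0$ points in a ball of radius $R$, use normal coordinates on this ball, and divide the $(i,j)$ block by $\mu_i\mu_j$. The resulting matrix has at most $k$ negative eigenvalues. Its diagonal blocks have trace
\[
\mu_i^{-1}\big(h-d^2u_i\big)(p_i)+o(1),
\]
which is at most $CR^{1-n}$ by \eqref{eq:crude}. By \eqref{eq:green} and \eqref{eq:crude}, its other blocks differ from $-D^2\Gamma(p_i-p_j)$ by at most $C(d\,r^{1-n}+d^2R^2r^{-n})+o(1)\le CR^{1-n}$. Since $R^{1-n}=o(R^{-n})$, this contradicts Lemma \ref{lem:earnshaw}. Hence $R\ge1/C$, and $r^{1-n}\le C/d$.

\medskip\noindent\emph{Step 2: $|\nabla\bar u|\le C$.} By Step 1,
\[
\Delta\bar u=\varrho-h+d^2\bar u,
\]
where $\varrho$ is bounded and supported within distance $2$ of the points. Given $p_i$, choose a sphere about it, of radius in $[1,2]$, at distance at least $1/C$ from all the points. Let $\mc S$ index the points inside. Multiply \eqref{eq:force} at $p_j$ by $\mu_j$ and sum over $j\in\mc S$ in normal coordinates. The mutual forces cancel up to $Cd\,r^{1-n}\le C$, so
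\begin{equation}\label{eq:cluster}
\Big|\sum_{j\in\mc S}\mu_j\nabla\bar u(p_j)\Big|\le C .
\end{equation}

First return to the original units. There $\bar u$ is bounded in $W^{2,s}$ for all $s<\infty$, so it subconverges in $C^1$ to a function $u_\infty$. By \eqref{eq:cluster}, $\nabla u_\infty=0$ at every limit of points $p_i$, and hence on the support of the weak limit of $\varrho$. Also $\Delta u_\infty=0$ almost everywhere on $\{\nabla u_\infty=0\}$. Therefore
\begin{equation}\label{eq:meanfield}
\Delta u_\infty=(u_\infty-h)\mathbf 1_{\{\nabla u_\infty\ne0\}},\qquad\int u_\infty=\lim\Big(\bar h-\frac1N\sum\mu_i\Big).
\end{equation}
In these units the left side of \eqref{eq:charge} is $\bar u(p_i)+O(d)$, by \eqref{eq:crude}. If $u_\infty>0$ everywhere, then eventually all $\mu_i>K$, which contradicts the second identity in \eqref{eq:meanfield}. In the same way $u_\infty$ is not everywhere negative. In particular $\min u_\infty\le0$, so $u_\infty$ is superharmonic near its minimum points. It is thus constant, and the constant is zero. In the rescaled units, with $L=\max|\nabla\bar u|$, we have shown
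\begin{equation}\label{eq:macro}
d^2\bar u\to0,\qquad dL\to0,\qquad\frac1N\sum\mu_i-\bar h\to0 .
\end{equation}

Suppose $L\to\infty$, and choose $x_0$ with $|\nabla\bar u(x_0)|\ge L/2$. The functions $L^{-2}(\bar u(\exp_{x_0}Lx)-\bar u(x_0))$ subconverge in $C^1_{\rm loc}(\R^n)$, and weakly in $W^{2,s}_{\rm loc}$, to a nonconstant $u_*$ with $|\nabla u_*|\le1$. The argument for \eqref{eq:meanfield} gives $\Delta u_*=-h_*\mathbf 1_{\{\nabla u_*\ne0\}}$ with a constant $h_*>0$. For every $\beta>0$,
\[
h_*\int|\nabla u_*|e^{-\beta|x|}\le-\int e^{-\beta|x|}\Delta u_*\le\beta\int|\nabla u_*|e^{-\beta|x|}.
\]
Taking $\beta<h_*$ gives a contradiction. So $L\le C$.

\medskip\noindent\emph{Step 3: separation and covering.} Step 0 now applies with $R=1$ and $\kappa=C$, so $r\ge1/C$. If a ball of radius $s+2$ contains no point, integrating $\Delta\bar u$ over the concentric ball of radius $s$ gives $s^n\le Cs^{n-1}$. This proves the covering statement.

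Let $\mathsf M:\R\to(\frac1{2K},2K)$ be the inverse of $(e+b)'$, which is Lipschitz, and put $\mathfrak m=\mathsf M(\bar u/\Lambda)$. By \eqref{eq:charge} and Step 2,
\begin{equation}\label{eq:mu}
\mu_i=\mathfrak m(p_i)+o(1),\qquad\nabla\mathfrak m=o(1).
\end{equation}
By \eqref{eq:macro}, $\mathfrak m$ takes a value in $[1/K,K]$ somewhere, and $|\bar u|\le C\Lambda$ at that point. Step 2 then gives $d^2\bar u=O(d)$ everywhere.

\medskip\noindent\emph{Step 4: constants independent of $K$ when $n=2$.} We claim that eventually
\begin{equation}\label{eq:universal}
\dist(p_i,p_j)\ge\frac{\sqrt{\mu_i}}{C_0},\qquad|\nabla u|\le C_0\Big(\sqrt{\mathfrak m}+\frac{\mathfrak m}{\min_j\dist(\cdot,p_j)}\Big).
\end{equation}
It suffices to prove this for every pointed limit in $\R^2$. By \eqref{eq:mu}, all charges of such a limit have the same value $\mu_*$. Divide lengths by $\sqrt{\mu_*}$ and the potential by $\mu_*$. We obtain a uniformly separated set of unit charges in exact equilibrium, in a constant background $h_*\in[\min h,\max h]$. Its smoothed potential has bounded gradient.

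After this rescaling, the diagonal traces in Step 1 tend to $h_*$. So Lemma \ref{lem:earnshaw} bounds the number of charges in a unit ball by $C_0$. Estimate \eqref{eq:cluster}, the last paragraph of Step 2, and Step 0 (with a nearly closest pair) apply to any sequence of planar configurations with these properties. They bound the gradient and the separation uniformly over this class, whose definition does not involve $K$. This proves \eqref{eq:universal}.

\medskip\noindent\emph{Step 5: the charges.} For $n\ge3$, read $C$ in place of $C_0$ in this step. Put $r_i=\sqrt{\mu_i}/(10C_0)$, so that the balls $B_{5r_i}(p_i)$ are disjoint. Define $\tilde u$ like $\bar u$, but smoothing the $i$-th singularity at scale $r_i$. Then $\tilde u-\bar u=O(1)$ and $|\nabla\tilde u|^2\le C_0\mathfrak m$. By \eqref{eq:green},
\[
\Delta\tilde u=\sum_i\varrho_i-h+O(d).
\]
Here $\varrho_i$ is radial about $p_i$, is supported in $B_{2r_i}(p_i)$, has integral $\mu_i$, and satisfies $|\varrho_i|\le C_0$.

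On this ball $\nabla(\tilde u-u_i)$ is the gradient of a radial function up to $O(d)$, and $\Delta u_i$ is constant up to $O(d)$. The mean value property and \eqref{eq:force} give
\[
\int\varrho_i\nabla\tilde u=\mu_i\nabla u_i(p_i)+O(d)=o(d\Lambda).
\]
Bogovskii's solution of the divergence equation \cite[Ch.~III]{Galdi} therefore gives $\varrho_i\nabla\tilde u=\dv T_i+o(d\Lambda)$. Both terms are supported in the ball, and $|T_i|\le C_0\mathfrak m$. The stress tensor $T=\nabla\tilde u\otimes\nabla\tilde u-\frac12|\nabla\tilde u|^2g$ has divergence $\Delta\tilde u\,\nabla\tilde u$. With $\mathbf T=h^{-1}(\sum T_i-T)$ we obtain
\[
\nabla\tilde u=\dv\mathbf T+o(d\Lambda),\qquad|\mathbf T|\le C_0\mathfrak m .
\]

Put $y=\tilde u/\Lambda$. Let $B$ be a ball of radius $s\in[1,1/(C_0d)]$, or let $B=\Sigma$ and $s=1/d$. Write $y_B$ for the mean and $\|\cdot\|_B$ for the root mean square on $B$. Ne\v cas' inequality $\|y-y_B\|_{L^2(B)}\le C_0\|\nabla y\|_{H^{-1}(B)}$, which is dual to Bogovskii's estimate, yields
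\begin{equation}\label{eq:necas}
\|y-y_B\|_B\le C_0\Lambda^{-1}\|\mathfrak m\|_B+o(1)\,sd .
\end{equation}
Taking $B=\Sigma$ shows that $y-y_\Sigma\to0$ in mean square. By \eqref{eq:macro} and \eqref{eq:mu}, $y_\Sigma=e'(\bar h)+o(1)$. The same holds for the means on balls of radius $1/(C_0d)$. We pass to radius about $1$ by at most $C_0\log(1/d)$ halvings, and note that $\nabla y=o(1)$.

If $n\ge3$, then $\Lambda$ is a negative power of $d$. Summing \eqref{eq:necas} gives $y=e'(\bar h)+o(1)$ uniformly, so $\mu_i=\bar h+o(1)$.

If $n=2$, then $\Lambda=\log(1/d)$ and $\mathfrak m\le2\pi|y|+2/K$. After absorbing a term in \eqref{eq:necas}, we find that each halving changes the mean by at most
\[
C_0\Lambda^{-1}\big(|y_B|+K^{-1}\big)+o(1)\,sd .
\]
As long as the means exceed $1/K$, they therefore stay in an interval $[1/C_*,C_*]$, with $C_*$ independent of $K$. Choose $K>20C_*$. Then all the means stay in this interval, and $\mu_i=2\pi y(p_i)+o(1)$ lies in $(1/K,K)$.

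In both cases $|\bar u|\le C\ell$ in the original units. The bound on $W_0$ follows from the second expression in \eqref{eq:WC}.
\end{proof}

From now on $K$, $b$ and $C_1$ are fixed, all constants may depend on them, and $\rho=d/(100C_1)$. H\"older norms on $\Sigma$ are taken after dividing lengths by $d$.

\subsection{Construction of the necks}\label{sec:necks}

Over a domain $D\subset\Sigma$, we describe a two-sheeted region by a pair $(u,v)$ as follows:
\begin{equation}\label{eq:w}
\Omega=\{|t-v|<w\},\qquad w=w(u,v)=u-\frac1h\Big(\frac{q+1}2u^2+(\p_th)\,uv\Big),
\end{equation}
with coefficients evaluated at $t=0$. The quadratic terms are chosen so that the operator acting on $u$ becomes $-\Delta+1$. Indeed, since $\Sigma$ is minimal, Taylor expansion gives $\mc X(\Omega,\alpha;D)=\int_D(\mc L_0+\mc R)$ with
\[
\mc L_0(u,v,\alpha)=\tfrac12\big(|\nabla u|^2+u^2\big)-hu+\tfrac12\big(|\nabla v|^2-qv^2\big)+(\alpha\cdot\p_t\phi)\,v .
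\]
The remainder $\mc R$ is a smooth function of $(x,u,v,\alpha,\nabla u,\nabla v)$. It vanishes to third order at zero, and it is of fourth order in the gradients when $u$, $v$ and $\alpha$ vanish. Hence
\begin{equation}\label{eq:outer}
|\mc R|\le C\theta d^2\qquad\text{when }\ |u|,|v|,|\alpha|\le C\theta\ \text{ and }\ |\nabla u|,|\nabla v|\le Cd .
\end{equation}
The same bound holds for all derivatives in $x$, $(u,v,\alpha)/\theta$ and $(\nabla u,\nabla v)/d$.

Fix $p\in\Sigma$, let $B=B_\rho(p)$, and let $x$ denote normal coordinates at $p$. Let $C_2$ be any large constant. \emph{Neck data} consist of $p$, $\alpha$, and boundary values $\su,\sv\in C^{2,1/2}(\p B)$ with means $\su_0,\sv_0$, such that
\[
\ell/C_2\le\su_0\le C_2\ell,\qquad|\sv_0|,|\alpha|\le C_2\theta,\qquad\|\su-\su_0\|_{C^{2,1/2}},\ \|\sv-\sv_0\|_{C^{2,1/2}}\le C_2d^2 .
\]
The \emph{natural variables} are $p/d$, $\su_0/\ell$, $(\sv_0,\alpha)/\theta$, $(\su-\su_0,\sv-\sv_0)/d^2$ and, when present, $\mu$. Derivatives in these variables are \emph{natural derivatives}. Extend the boundary values to $B$ by solving the Euler--Lagrange equations of $\mc L_0$:
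\begin{equation}\label{eq:extension}
(-\Delta+1)\hat u=h,\qquad(\Delta+q)\hat v=\alpha\cdot\p_t\phi .
\end{equation}

For $y\asymp\ell$ there is a unique $\tau\asymp\tau_0$ with $y_\tau(\rho)=y$. Let $A(y)$ be the Euclidean area of that half catenoid over $\{|x|\le\rho\}$, minus the area of this disc. The first variation formula gives $A'(y)=|S^{n-1}|\tau^{n-1}$. So $A''\asymp d^n/\ell$, and the Legendre transform $A^*$ satisfies $(A^*)'(m)=y_\tau(\rho)$ for the catenoid of flux $m$.

We center the neck with the constraint
\[
\mathbf c(\Omega,p):=\int_\Omega x\,\zeta\big(|x|/\tau_1\big)\,dx\,dt=0 .
\]
Here $\tau_1$ is a fixed multiple of $\tau_0$, much larger than all the waists that occur.

\begin{proposition}\label{prop:neck}
For large $N$, neck data determine smoothly a region $\Omega$ over $B$, bounded by an embedded copy of $S^{n-1}\times[-1,1]$, with the following properties.
\begin{enumerate}
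\item Near $\p B$ the region has the form \eqref{eq:w}, with boundary values $(\su,\sv)$. It is critical for $\mc X(\cdot,\alpha;B)$ under the constraint $\mathbf c(\Omega,p)=0$. After a vertical translation and a dilation by some $1/\tau\asymp1/\tau_0$, its boundary converges locally in $C^2$ to the unit catenoid as $N\to\infty$.
\item Put $I=\mc X(\Omega,\alpha;B)$. Then
\[
P_0:=I-A(\hat u(p))-\int_B\mc L_0(\hat u,\hat v,\alpha)
\]
is $O_*(d^n\theta\tau_0)$, as are all its natural derivatives.
\item The derivative of $P_0$ in $(\su,\sv)$ is integration over $\p B$ against a density $\sigma$. This density and all its natural derivatives are $O_*(\tau_0)$ in $C^{1,1/2}(\p B)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the approximate neck.} Put $\hat w=w(\hat u,\hat v)$ and $y=\hat w(p)$. Choose $\tau$ with $y_\tau(\rho)=y$, and let $m=A'(y)$. The functions $\hat w$ and $\hat v$ have gradient $O(d)$ and Hessian $O(1)$. Their Euclidean Laplacians are $-h+O(\theta)$ and $O(\theta)$. The corresponding H\"older bounds also hold.

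Let $X(s,\omega)$ be the unit catenoid of \S\ref{sec:catenoid}, with horizontal radius $r(s)$, truncated at $r=\rho/\tau$. Let $\varsigma(s)$ be smooth and odd, with $\varsigma=1$ for $s\ge1$. Let $\mathbf n$ be a vector field along $X$ which respects its symmetries, has normal component $1$, and is vertical for $|s|\ge1$. For $\varphi$ vanishing on the boundary, consider
\begin{equation}\label{eq:ansatz}
\tau(X+\varphi\,\mathbf n)+\xi\,\p_t,\qquad\xi=\hat v+\varsigma(s)(\hat w-y),
\end{equation}
where $\hat v,\hat w$ are evaluated at the horizontal projection of $\tau X$. These hypersurfaces have the required boundary values.

Let $H_\alpha=(1+\alpha\cdot\phi)H+\alpha\cdot\p_\nu\phi$. We claim that for $\varphi=0$,
\begin{equation}\label{eq:residual}
|H_\alpha-h|\le Cd\,(d/|x|)^n,
\end{equation}
with the same bound for the H\"older seminorm at scale $|x|$. Along the hypersurface the metric is Euclidean up to $O(\theta)$ and has bounded derivatives. For $|s|\le2$, we have a catenoid perturbed by $O(d)$ in scale invariant norms, so $H_\alpha-h=O(d/\tau)$. This is \eqref{eq:residual}, because $\tau^{n-1}\asymp d^n$. For $|s|\ge1$ the sheets are graphs $t=\pm y_\tau+\xi$, with $|Dt|\le Cd^n|x|^{1-n}$ and $|D^2t|\le Cd^n|x|^{-n}$. The catenoid and $\Sigma$ are minimal, so
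\[
H_\alpha=\mp\Delta\xi+O\big(d\,|D^2t|+|Dt|+\theta\big).
\]
Since $\mp\Delta\xi=h+O(\theta)$, the claim follows.

\medskip\noindent\emph{Step 2: the correction.} We solve $\mc M(\varphi,\lambda)=0$ for $\varphi$ and $\lambda\in\R^n$, where
\[
\mc M(\varphi,\lambda)=\Big(\tau(H_\alpha-h)-\frac{\lambda\cdot x\,\zeta(|x|/\tau_1)}{\tau\sqrt{\det g}},\ \ \tau^{-n-2}\,\mathbf c(\Omega,p)\Big).
\]
Use the norms of Lemma \ref{lem:catenoid}. By \eqref{eq:residual}, the first component of $\mc M(0,0)$ is $O(d\,r^{-n})$. The second is $O(d)$ by the symmetry of the catenoid. As $n\ge(n+2)/2$, we get $\|\mc M(0,0)\|\le Cd$.

The derivative of $\mc M$ differs from the operator of Lemma \ref{lem:catenoid} by $O(d+\|(\varphi,\lambda)\|)$, and the inverse of that operator is $O_*(1)$. The contraction principle gives a locally unique solution with $\|(\varphi,\lambda)\|\lesssim d$. By uniqueness it does not depend on the frame at $p$ or on the sign of $t$. It is embedded, because for $|x|\ge2\tau$ the height $y_\tau(|x|)\ge C^{-1}\max\{\tau,|x|\ell/d\}$ dominates the perturbation $Cd|x|+O_*(d\tau)$. This proves (1).

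\medskip\noindent\emph{Step 3: the energy.} Along the segment from $0$ to $\varphi$, the first variation formula shows that $\mc X$ changes by $O_*(d^2\tau^n)$. So we may take $\varphi=0$. We compute modulo $O_*(\theta\tau^n)=O_*(d^n\theta\tau_0)$.

Relative to the catenoid, the Euclidean area element of \eqref{eq:ansatz} is
\[
\big((1+\nabla\xi\cdot\nabla t)^2+(1-|\nabla t|^2)|\nabla\xi|^2\big)^{1/2},
\]
with gradients taken on the catenoid. Here $|\nabla\xi|\le Cd\le C|\nabla t|$ and $\int|\nabla t|^2\lesssim\tau^n$. Since $t$ is harmonic, the linear term integrates to a boundary term. Thus half the Euclidean area, minus the area of the disc, is
\[
A(y)+m(\hat w_0-y)+\tfrac12\int_B\big(|\nabla\hat w|^2+|\nabla\hat v|^2\big),
\]
where $\hat w_0$ is the mean of $\hat w$ on $\p B$. With $G_0=\Gamma(|x|)-\Gamma(\rho)$, Green's formula gives $\hat w_0-y=-\int_BhG_0+O(\theta d^2)$.

The true weighted area element is the Euclidean one times $\mathsf j\,(1+O(\theta|\nu'|^2))$. Here $\nu'$ is the horizontal part of the Euclidean normal, $\int|\nu'|^2\lesssim\tau^n$, and $\mathsf j=(1+\alpha\cdot\phi)\sqrt{\det g}=1+O(\theta)$. Moreover
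\[
\mathsf j(x,t)=\mathsf j(x,0)+\big((\alpha\cdot\p_t\phi)\,t-\tfrac12qt^2\big)\sqrt{\det g(x,0)}+O(\theta^3).
\]
Outside a ball of radius $C\tau$, the two sheets lie symmetrically about $\hat v$ at distance $O(\ell)$. So passing to the true area, for both the neck and the disc, adds $\int_B((\alpha\cdot\p_t\phi)\hat v-\frac12q\hat v^2)$.

Finally, $y_\tau'+mG_0'=O((\tau/|x|)^{3n-3})$ for $|x|\ge2\tau$. Hence $y_\tau-y+mG_0$ has $L^1$ norm $O_*(\tau^{n+1})$, and $\frac12\int_\Omega h$ equals $\int_Bh(\hat w-mG_0)$ up to an admissible error. The two terms containing $G_0$ cancel. Since $\hat w-\hat u=O(\theta\ell)$ and $\nabla(\hat w-\hat u)=O(\theta d)$, we may replace $\hat w$ by $\hat u$. We may also add $\frac12\int_B\hat u^2=O(d^n\ell^2)$. This proves $P_0\lesssim d^n\theta\tau_0$.

\medskip\noindent\emph{Step 4: the flux.} The constraint does not involve $(\su,\sv)$. So the derivative of $I$ in these variables is the boundary flux of the Lagrangian $\mc L_0+\mc R$. The derivative of $I-P_0$ is the boundary flux of $\mc L_0$ for the pair $(\hat u-A'(\hat u(p))G_B,\hat v)$, where $G_B$ is the Dirichlet Green function of $-\Delta+1$ on $B$ with pole $p$.

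Near $\p B$, the gradient of this pair differs from that of the actual pair $(u,v)$ by $O_*(\tau_0)$ in $C^{1,1/2}$. Indeed, $\varphi$ contributes $O_*(\tau)$, the substitution \eqref{eq:w} contributes $O(\theta d)$, and $\nabla(y_\tau+mG_B)=O(d^2)$. By \eqref{eq:outer}, the flux of $\mc R$ is $O(\theta d)$. Hence $\sigma\lesssim\tau_0$.

\medskip\noindent\emph{Step 5: derivatives.} We use a consequence of the Landau--Kolmogorov interpolation inequality, applied along lines. Suppose a function of the natural variables is $O_*(d^\gamma)$, and each of its derivatives is $O(d^{-\gamma'})$, with $\gamma'$ independent of the order. Then all its derivatives are $O_*(d^\gamma)$ on a slightly smaller domain. The loss of domain is harmless, since $C_2$ is arbitrary.

Identify the truncated catenoids for nearby $\tau$ by reparametrizing $s$ near the ends. Natural derivatives preserve the scale invariant bounds on \eqref{eq:ansatz} and on the metric. So the derivatives of $\mc M$ that involve $(\varphi,\lambda)$ at least once are bounded, and interpolation applies to $\mc M(0,0)$. Differentiating $\mc M=0$ then shows inductively that all natural derivatives of $(\varphi,\lambda)$ are $O_*(d)$. Interpolation now applies to $P_0$ and $\sigma$, which proves (2) and (3).
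\end{proof}

We now prescribe the flux $m=\mu d^n$, $\mu\in[\frac1{2K},2K]$, instead of the mean height. Put
\[
I_m=m\,\hat u(p)-A^*(m)+\int_B\mc L_0(\hat u,\hat v,\alpha),\qquad P=\min_\kappa\,(I-I_m)(p,\alpha,\su+\kappa,\sv),
\]
where $\kappa$ ranges over constants with $\su_0+\kappa\in[\ell/C_2,C_2\ell]$. Then $P$ is defined for every value of $\su_0$ and does not depend on it.

Let $y$ be the value at $p$ of the extension of $\su+\kappa$. It is affine in $\kappa$, with slope $1+O(d^2)$. The function being minimized is $A(y)-my+A^*(m)+P_0$. It is strictly convex in $y$, and its minimum is attained at an interior point $y^*=(A^*)'(m)+O_*(\theta\tau_0)$. In particular $A'(y^*)-m\lesssim d^n\theta$, which changes the density by $O_*(d\theta)$. Thus $P$ satisfies the estimates (2) and (3) of Proposition \ref{prop:neck}. Also
\begin{equation}\label{eq:mismatch}
\p_m(I_m+P)=\hat u(p)-y^* ,
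\end{equation}
and when this vanishes we have $\kappa=0$ and $I_m+P=I$.

\subsection{Reduction to the Coulomb energy}\label{sec:reduction}

Let $(p,\mu)\in\mc C_z$ be arbitrary, and put $B_i=B_\rho(p_i)$. We first define a cutoff that detects where gluing is possible. For $x'\in\Sigma$, take
\[
\prod_{i\ne j}\Big[1-\zeta\Big(\frac{\dist(x',p_i)}{7d}\Big)\zeta\Big(\frac{\dist(p_i,p_j)}{10\rho}\Big)\Big]
\]
and average it in each of $p_1,\dots,p_N$ against a smooth probability kernel of radius $\rho$. Call the result $\chi_1(x')$. Each of its partial derivatives of order $j$ in the points is $O(d^{-j})$, and it depends only on the points within $15d$ of $x'$. Put
\[
\chi_2(x')=\zeta\Big(C_3^{-1}d^{-n-2}\int_{B_d(x')}\big(|\nabla\bar u|^2+\bar u^2\big)\Big).
\]
Let $\chi$ be the average of $\chi_1\chi_2$ against a smooth probability kernel of radius $d/2$. Fix $C_3$ so large that $\chi\equiv1$ for all configurations near one that satisfies the conclusions of Proposition \ref{prop:coulomb}.

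Call $p_i$ \emph{isolated} if it is more than $6\rho$ from all other points. If $\chi(x)\ne0$, then every point within $5d$ of $x$ is at least $8\rho$ from all others. Interior estimates for $\bar u$ then give
\[
|u_{p,m}|\le Cd,\qquad|\nabla^ju_{p,m}|\le C_jd^{2-j}\quad(j\ge1)\qquad\text{on }B_{d/4}(x)\setminus\textstyle\bigcup_iB_{\rho/2}(p_i).
\]
We fix $C_2$ large compared with these constants and with $K$.

The unknown is $\Psi=(\psi,v,\alpha)$. Here $\psi$ and $v$ are continuous on $\Sigma$, and piecewise $C^{2,1/2}$ with respect to the spheres $\p B_i$ of the isolated points. With piecewise H\"older norms, set
\[
\|\Psi\|=|\alpha|+\sup|(\psi,v)|+\|\nabla(\psi,v)\|_{C^{1,1/2}} .
\]
Here $\nabla$ is the gradient in the unscaled metric. A linear functional has $\|\cdot\|_*\le1$ if it has the form
\[
\Psi\mapsto\int_\Sigma\big(\mathbf F\cdot\nabla(\psi,v)+\mathbf f\cdot(\psi,v)\big)+\mathbf a\cdot\alpha,\qquad\|\mathbf F\|_{C^{1,1/2}},\ \|\mathbf f\|_{C^{0,1/2}},\ |\mathbf a|\le1 .
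\]
For $\|\Psi\|\le\theta$, put $u=u_{p,m}+\psi$ and define
\begin{align*}
\mc Q(\Psi)&=\frac12\int_\Sigma\big(|\nabla\psi|^2+\psi^2+|\nabla v|^2-qv^2\big)+\int_\Sigma(\alpha\cdot\p_t\phi)\,v-\frac12|\alpha|^2,\\
\mc N(\Psi)&=\int_{\Sigma\setminus\bigcup B_i}\chi\,\zeta(u/\theta)\,\mc R+\sum_i\chi(p_i)\,P\big(p_i,m_i,\alpha,u|_{\p B_i},v|_{\p B_i}\big),\\
W&=W_C+\sum_i\Big(\tfrac12m_i^2\gamma(p_i)+A^*(m_i)\Big).
\end{align*}
Here $\gamma(p)$ is the value at $p$ of $G(\cdot,p)-G_{B_\rho(p)}$.

\begin{lemma}\label{lem:linear}
If $\|\Xi\|_*\le1$, then $D\mc Q(\Psi)=\Xi$ has a unique solution, and $\|\Psi\|\le C\log(1/d)$.
\end{lemma}

\begin{proof}
The $(v,\alpha)$ part of $2\mc Q$ is the Hessian of $\mc B_z$, which is nondegenerate. So there is a unique weak solution. The $W^{1,s}$ estimate for large $s$ bounds $\alpha$ and the unscaled $C^{0,1/2}$ norm of $(\psi,v)$.

Each component is therefore $(-\Delta+1)^{-1}(-\dv\mathbf F+\mathbf f')$, with $\mathbf f'$ bounded in $C^{0,1/2}$. Near a given point, split $\mathbf F$ by a cutoff at scale $d$. Since $|\nabla^2G|\le C\dist^{-n}$, the far part contributes at most $C\log(1/d)$ to the gradient and its scaled derivatives. The near part and $\mathbf f'$ contribute at most $C$, by the Schauder estimates for transmission problems \cite[Ch.~3]{LU}. These estimates are uniform, since at scale $d$ the spheres have fixed radius and separation.
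\end{proof}

\begin{proposition}\label{prop:reduction}
For large $N$, the functional $\mc Q+\mc N$ has a unique critical point with $\|\Psi\|\le\theta$, and $\|\Psi\|\lesssim\tau_0$. Define $E$ by
\[
W_0+E=W-(\mc Q+\mc N)(\Psi)+d^n\ell\sum_ib(\mu_i).
\]
Then $E$ is smooth in $(z,p,\mu)$. As $N\to\infty$, it tends to zero uniformly and is an $\eta$-error with $\eta\to0$.
\end{proposition}

\begin{proof}
We claim that $\|D\mc N\|_*\lesssim\tau_0$, with Lipschitz constant $O_*(\tau_0/\theta)$ in $\Psi$. For the integral term this follows from \eqref{eq:outer}, which gives $\mathbf F=O(\theta d)$ and $\mathbf f,\mathbf a=O(d^2)$.

For a neck term, the $u$ component of the density $\sigma$ has integral zero. The $v$ component has integral $\p P/\p\sv_0\lesssim d^n\tau_0$. On $B_i$, let $\mathbf f=|B_i|^{-1}\int\sigma$, and let $\mathbf F$ be the gradient of a function with Laplacian $\mathbf f$ and normal derivative $\sigma$. This represents $\sigma$ with $\mathbf F,\mathbf f\lesssim\tau_0$. The $\alpha$ derivatives of the at most $d^{-n}$ neck terms sum to $O_*(\tau_0)$. A variation of $\Psi$ of norm $\theta$ changes the natural variables by $O(1)$, so the Lipschitz bound follows in the same way.

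Since $\tau_0/\theta$ is a positive power of $d$, Lemma \ref{lem:linear} and the contraction principle give $\Psi$. Its critical value $E_1=(\mc Q+\mc N)(\Psi)$ is $O_*(\theta\tau_0)$.

To move an isolated point $p_i$, pull $\Psi$ back by diffeomorphisms that are supported in $B_{2\rho}(p_i)$, are bounded at scale $d$, and match normal coordinates on $B_i$. A point that is not isolated needs no such step, since $\chi$ vanishes near it. By uniqueness, $\Psi$ does not depend on whether spheres away from the support of $\chi$ are included in the function space. We treat $z$ by similar local identifications. The implicit function theorem shows that $E_1$ is smooth, and its first derivatives may be computed with $\Psi$ fixed.

Put $r=d+\dist(x,p_i)$. Under $d\nabla_{p_i}$, the cutoff $\chi$, the scaled gradients and the natural variables of a neck at $x$ change at rate $O((d/r)^n)$. The variable $u/\theta$, on which $P$ does not depend, changes at rate $O(d^{n+1}r^{1-n}/\theta)$. The form $\mc Q$ changes only through the pullback, at rate $O(d^n\|\Psi\|^2)$. By \eqref{eq:outer} and the estimates for $P$,
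\begin{equation}\label{eq:forceerror}
d\,|\nabla_{p_i}E_1|\le Cd^2\int_\Sigma d^{n+1}r^{1-n}+O_*(\theta\tau_0)\int_\Sigma(d/r)^n\le Cd^{n+3}+O_*(d^n\theta\tau_0).
\end{equation}
Under $\p_{\mu_i}$ the two rates are $O((d/r)^{n-1})$ and $d^nG(x,p_i)/\theta$. Hence
\[
|\nabla_{p_i}E_1|+|\p_{\mu_i}E_1|\le Cd^{n+2}+O_*\big(d^n\tau_0\,\theta/d\big)=o(d^n\ell).
\]
All the rates under $d\nabla_{p_j}$ are bounded, so differentiating the equation for $\Psi$ gives $\|d\nabla_{p_j}\Psi\|\lesssim\tau_0\ll\theta$. Applying $d\nabla_{p_j}$ to the terms estimated in \eqref{eq:forceerror} therefore preserves their bounds. Thus $|\nabla_{p_i}\nabla_{p_j}E_1|\lesssim d^{n+1}+d^{n-2}\theta\tau_0$, which is $o(d^n)$.

It remains to consider
\[
E+E_1=\sum_i\Big(\tfrac12m_i^2\big(\gamma(p_i)-\Gamma(d)\big)+A^*(m_i)-d^n\ell\,e(\mu_i)\Big).
\]
By \eqref{eq:green}, $\gamma-\Gamma(d)$ and $\nabla\gamma$ are $O(d^{2-n})$, and $\nabla^2\gamma=O(d^{1-n})$. Together with \eqref{eq:height} and $A^*\lesssim d^n\tau_0$, this gives the required bounds.
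\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:doubling}}

\emph{Step 1: a critical point of bounded index.} The spaces $\mc C_z$ form a fiber bundle $\mc C$ over $Z$. On it, $\mc W=W_0+E$ is proper and bounded below. Fix a large $N$. The fiberwise critical points of $\mc W$ form a compact set: the argument of Step 0 in Proposition \ref{prop:coulomb} keeps the points apart, and the equation for $\mu_i$ then bounds $b'(\mu_i)$.

Let $\beta>0$ be small and independent of $N$. Let $\vartheta:\R\to(-\beta,\beta)$ be an increasing diffeomorphism equal to the identity near $0$. We claim that
\[
\mc E=-f+\vartheta\circ\mc W
\]
has a critical point of index at most $k$ over the interior of $Z$. If $k=0$, or if $\max_Zf>\max_{\p Z}f+2\beta$, take a minimum point.

In the remaining case $\min_Zf<\min_{\p Z}f$. Choose a regular value $c$ between these two numbers and replace $Z$ by $Z\cap\{f\le c\}$. Take $\beta$ so small that $[c-3\beta,c]$ consists of regular values. Since $H_k(Z,\p Z;\Z_2)\ne0$, there is a map $(D^j,\p D^j)\to(Z,\p Z)$ with $j\le k$ that cannot be deformed into $\p Z$ relative to its boundary. Lift it to $\mc C$. On the boundary of the lifted disc, $\mc E<-c+\beta$.

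Choose $T$ larger than $\mc W$ on the disc and on all fiberwise critical points. Along $\{\mc W=T\}$, the negative fiberwise gradient of $\mc W$ decreases both $\mc E$ and $\mc W$. So $\mc E$ has a descending pseudo-gradient flow that preserves $\{\mc W\le T\}$. The compact set $\{\mc W\le T,\ \mc E\ge-c+\beta\}$ lies over the interior of $Z$.

Suppose all critical points in this set have index greater than $k$. This remains true after a $C^2$-small perturbation of $\mc E$ to a Morse function. The disc can then be moved off all the stable manifolds and pushed, relative to its boundary, into $\{\mc E\le-c+2\beta\}$. That set lies over the collar $\{f\ge c-3\beta\}$ of $\p Z$, contrary to the choice of the disc. This proves the claim.

Since $\vartheta'>0$, our critical point is a fiberwise critical point of $\mc W$ of index at most $k$. For large $N$, Propositions \ref{prop:coulomb} and \ref{prop:reduction} apply. They show that near this point $\vartheta\circ\mc W=\mc W$, $b(\mu_i)=0$, $\chi\equiv1$, and $\zeta(u/\theta)\equiv1$ outside the balls. Hence
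\[
\mc J=f-W+\mc Q+\mc N
\]
is critical there in all the variables $(z,p,m,\Psi)$.

\medskip\noindent\emph{Step 2: the heights match.} The term $\mc N$ does not depend on the values of $\Psi$ inside the balls. So in each ball $(-\Delta+1)\psi=0$, and $v$ solves its equation in \eqref{eq:extension}. Restrict $\mc J$ to such $\Psi$. They are parametrized by $\alpha$ and the \emph{outer fields} $(u,v)$ on $\Sigma\setminus\bigcup B_i$.

Let $G_i=G(\cdot,p_i)-G_{B_i}$, with $G_{B_i}$ extended by zero. Then $\hat u=U-\sum m_iG_i+\psi$ equals $u$ outside the balls, and is the extension \eqref{eq:extension} inside them. We have $\langle G_i,\xi\rangle_{H^1}=\xi(p_i)$ whenever $(-\Delta+1)\xi=0$ in $B_i$. Expanding the square gives
\[
\int_\Sigma\Big(\tfrac12|\nabla\hat u|^2+\tfrac12\hat u^2-h\hat u\Big)+\sum_i\big(m_i\hat u(p_i)-A^*(m_i)\big)=-W+\tfrac12\|\psi\|_{H^1}^2 .
\]
Therefore
\[
\mc J=f(z)-\tfrac12|\alpha|^2+\int_{\Sigma\setminus\bigcup B_i}(\mc L_0+\mc R)+\sum_i(I_{m_i}+P).
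\]
Vary $m_i$ with the outer fields fixed. By \eqref{eq:mismatch}, the shift $\kappa$ vanishes for every neck. So the necks of Proposition \ref{prop:neck} attach continuously to the outer sheets, and $u\asymp\ell$ on each $\p B_i$.

Every point is within $C_1d$ of a neck, $|\nabla u|\le Cd$, and $d^2=o(\ell)$. Hence $u$ and $w$ are positive outside the balls. We obtain a region $\Omega$ with embedded, piecewise $C^2$ boundary, and $\mc J=\mc F(z,\Omega,a_z+\alpha)$.

\medskip\noindent\emph{Step 3: the multipliers vanish.} For nearby values of $z$, $p$, $\alpha$ and the outer fields, define $m_i$ by the affine equation $\p_\kappa(I-I_{m_i})|_{\kappa=0}=0$. The shifts then remain zero, and the identity $\mc J=\mc F$ persists. So $\mc F$ is critical within this family of regions, all of which satisfy $\mathbf c(\Omega,p_i)=0$.

Varying the outer fields shows that the outer sheets solve $H_\alpha=h$ and that the fluxes match across each $\p B_i$. Near $\p B_i$ each sheet is thus a Lipschitz weak solution, and hence smooth. It follows that the first variation of $\mc F$ in $\Omega$ equals $\sum_i\lambda_i\cdot\delta\mathbf c(\Omega,p_i)$ for some $\lambda_i\in\R^n$. Varying $\alpha$ preserves the constraints, so $\p_a\mc F=0$.

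Varying $p_i$ and differentiating the constraint gives $\lambda_i\cdot\p_p\mathbf c(\Omega,p_i)=0$. By the divergence theorem,
\[
\p_p\mathbf c=-\int_{\p\Omega}\zeta(|x|/\tau_1)\,x\otimes\nu'+o(\tau_0^{n+1}).
\]
On the catenoid, $\nu'$ is a negative multiple of $x$. So $\tau_0^{-n-1}\p_p\mathbf c$ is close to a multiple of the identity that is bounded below, and $\lambda_i=0$.

Now $\mc F$ is critical in $\Omega$ and in $a$. Varying $z$ in \eqref{eq:F} gives $a=0$. Thus $Y_N=\p\Omega$ is a smooth doubling with $N$ necks, and has mean curvature $h$ in the original metric.

Finally, $a_z=-\alpha\to0$, so limits of the $\Sigma_{z_N}$ are minimal by \eqref{eq:family}. Outside the balls of radius $\theta$ about the $p_i$, the two sheets have height and slope tending to zero. The area over these balls is $O(N\theta^n)=o(1)$. This gives the varifold convergence. \qed

\section{Proof of Theorem \ref{thm:main}: Extension to arbitrary metrics}\label{sec:metrics}

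Let $M$ be as in Theorem \ref{thm:main}. Replacing $h$ by $-h$ if necessary, we have $h>0$ in $\Int M$. Theorem \ref{thm:main} and Corollary \ref{cor:CMC} then follow from Theorem \ref{thm:doubling} and the next statement.

\begin{proposition}\label{prop:essential}
The interior of $M$ contains an essential family.
\end{proposition}

\emph{Throughout this section we suppose that it does not.} In particular, every minimal hypersurface in $\Int M$ is degenerate. Minimal hypersurfaces are understood to be closed, connected and embedded unless we say otherwise.

Extend $M$ to $M'$ by attaching thin collars to $\p M$. By strict stability, graphs of multiples of the first eigenfunction foliate a two-sided neighborhood of $\p M$, with mean curvature vectors pointing strictly toward $\p M$. We take the collars to be unions of such leaves. By the maximum principle, a minimal hypersurface in $M'$ is either a component of $\p M$ or lies in $\Int M$, and in the second case it is not contained in this neighborhood.

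\subsection{Cores and stable hypersurfaces}

A \emph{core} is a nonempty connected open set $O$ with $\overline O\subset\Int M$, whose boundary is smooth and has mean curvature vector pointing strictly out of $O$. For example, $M$ minus a thin neighborhood of $\p M$ is a core.

\begin{lemma}\label{lem:cores}
Every closed connected hypersurface in $\Int M$ separates $M$, and any two cores intersect.
\end{lemma}

\begin{proof}
Let $D\subset M$ be a compact domain, each of whose boundary components is strictly mean convex or a component of $\p M$. We claim that every class in $H_n(D;\Z_2)$ is a sum of components of $\p M$.

Suppose not, and minimize area in such a class within $D$ together with the adjacent collars. The boundary is a barrier and $n+1\le7$. So the minimizers are smooth, embedded, possibly disconnected minimal hypersurfaces, and they form a smoothly compact set. Each has a component in $\Int M$. Let $\mathsf a$ be the area of one such component, and let $\mc K$ be the compact set of all interior components of minimizers that have area $\mathsf a$. A hypersurface near $\mc K$ has area at least $\mathsf a$, with equality only if it belongs to $\mc K$. By \eqref{eq:family}, the family of Lemma \ref{lem:family} has $f\ge\mathsf a$ near $\Phi(\mc K)$, with equality exactly on $\Phi(\mc K)$. It is therefore essential, a contradiction.

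The case $D=M$ gives the first statement. Suppose two cores $O_0,O_1$ are disjoint. Shrink them so that their closures are disjoint, and apply the claim to the class of $\p O_0$ in $D=M\setminus(O_0\cup O_1)$. It shows that $O_0$, together with some components of $D$, is open and closed in $M$. This set misses $O_1$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:stable}
\begin{enumerate}
\item If $\Sigma\subset\Int M$ is a stable minimal hypersurface, then every minimal hypersurface in a small neighborhood of $\Sigma$ is stable.
\item Given finitely many disjoint stable minimal hypersurfaces in $\Int M$, there is a core whose closure misses all of them.
\end{enumerate}
\end{lemma}

\begin{proof}
The hypersurface $\Sigma$ is two-sided, stable and degenerate, so its Jacobi fields are the multiples of one positive function. Apply Lemma \ref{lem:family} with $\mc K=\{\Sigma\}$, $k=1$ and $\p_\nu\phi>0$. At $\Sigma$, the velocity $\p_z\Sigma_z$ is the Jacobi field with $d\Phi=1$, so the $\Sigma_z$ foliate a neighborhood. By \eqref{eq:family}, the mean curvature of $\Sigma_z$ has the sign of $f'(z)$.

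The family is not essential, so $f'$ does not change sign. By the maximum principle, applied at the highest or the lowest leaf that it meets, every minimal hypersurface in this neighborhood is a leaf. At a minimal leaf $f'=f''=0$. So its positive velocity is a Jacobi field, and it is stable. This proves (1).

Starting from $\Sigma$, continue through intervals of minimal leaves in both directions as far as possible. These leaves are stable and have the same area. They are disjoint, since they separate $M$ and move monotonically. By Theorem \ref{thm:sharp}, the process stops at a leaf in $\Int M$ in each direction. Call the resulting compact foliated region the \emph{block} of $\Sigma$; it may be a single leaf.

Apply Lemma \ref{lem:family} to the set of leaves of the block, with $k=1$ and $\phi$ a multiple of the leaf parameter. As before, we get a foliation of a neighborhood of the block on which $f'$ does not change sign. By maximality, $f'$ does not vanish identically just beyond either end. So on one side of the block, which we call \emph{contracting}, there are arbitrarily close leaves whose mean curvature vector points strictly toward the block.

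By the maximum principle, the blocks of disjoint hypersurfaces are equal or disjoint. If there are $j$ distinct blocks, their complement has $j+1$ components. At most $j$ of these lie on the non-contracting side of an adjacent block. Take one of the remaining components, and trim it along leaves near its adjacent blocks and near $\p M$. The result is a core, which proves (2).
\end{proof}

\subsection{A mountain pass between cores}

\begin{lemma}\label{lem:pass}
Fix cores $O_0,O_1$, and a sign $\sigma_j$ for each component of $\p M$. Suppose that for each small $\eps$ there is a path in $C^1(M';[-1,1])$ with the following properties:
\begin{enumerate}
\item $E_\eps\le c+o(1)$ along the path;
\item each member equals $\sigma_j$ on the $j$-th collar, outside an $o(1)$-neighborhood of $M$;
\item one endpoint equals $-1$ on a fixed neighborhood of $\overline{O_0}$, and the other equals $1$ on a fixed neighborhood of $\overline{O_1}$.
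\end{enumerate}
Then $\Int M$ contains a minimal hypersurface of index one and area at most $c$.
\end{lemma}

\begin{proof}
\emph{Barriers.} For a core $O$, let $s$ be a smooth function that is negative in $O$, positive outside $\overline O$, and equal to the signed distance near $\p O$. Then $\Delta s<0$ near $\p O$. The function $u^O=\mathbb H(s/\eps)+\eps^2$ satisfies
\[
-\eps^2\Delta u^O+V'(u^O)=-\eps\,\mathbb H'\Delta s+\eps^2V''(\mathbb H)+O(\eps^4)>0
\]
for small $\eps$, because $V''(\mathbb H)\ge1$ wherever $\mathbb H'$ is small. In the same way, a leaf in the middle of the $j$-th collar gives a strict supersolution $u^j$, with $s>0$ on the side containing $M$.

Choose a countable, smoothly dense family of cores that includes $O_0$ and $O_1$. For each $\eps$ use finitely many of them, with the number tending slowly to infinity as $\eps\to0$. In the space of $C^1$ functions with boundary values $\sigma_j$, put
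\[
\mc O_-=\{u:\ u<u^O\text{ for one of these cores }O\},\qquad\mc O_+=\{u:\ -u<u^O\text{ for one of these cores }O\}.
\]
These sets are open. They are disjoint by Lemma \ref{lem:cores}. The given path joins them, and its members satisfy $-\sigma_ju<u^j$ for all $j$.

\medskip\noindent\emph{The flow.} Fix $\eps$ and $\kappa>\sup|V''|$. By the Sard--Smale theorem, there are arbitrarily small $\xi\in C^{0,1/2}$ for which all solutions of $-\eps^2\Delta u+V'(u)=\xi$ with our boundary values are nondegenerate. Let $T(u)$ have these boundary values and solve
\[
(-\eps^2\Delta+\kappa)T(u)=\kappa u-V'(u)+\xi .
\]
The equation $\dot u=T(u)-u$ defines a smooth complete flow on $C^1$, which is a gradient flow for the energy with forcing $\xi$. The map $T$ is compact and preserves order. So the flow preserves $\mc O_-$, $\mc O_+$ and the inequalities $-\sigma_ju<u^j$. Each forward orbit is bounded and precompact, and hence converges to an equilibrium.

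The stable manifold of an equilibrium has codimension equal to its index. Perturb the path so that it misses those of codimension at least two. The points of the path whose orbits enter $\mc O_-$, and those whose orbits enter $\mc O_+$, form disjoint nonempty open sets. Hence some orbit enters neither, and its limit has index at most one. Letting $\xi\to0$, we obtain a critical point $u_\eps\notin\mc O_-\cup\mc O_+$ of $E_\eps$. It has index at most one and energy at most $c+o(1)$, and it satisfies $|u_\eps|\le1$ and $-\sigma_ju_\eps\le u^j$.

\medskip\noindent\emph{The limit.} The last inequalities show that $|u_\eps|\to1$ near $\p M'$. Let $S$ be the possibly disconnected hypersurface given by Theorem \ref{thm:AC}. Suppose that all components of $S$ in $\Int M$ are stable, or that there are none. By Lemma \ref{lem:stable}, some core $O$ in our countable family has closure disjoint from $S$. Along a subsequence, $u_\eps\to\pm1$ uniformly near $\overline O$, with one sign.

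There $\eps^2\Delta(1\mp u_\eps)\ge1\mp u_\eps$, so the convergence is exponentially fast on a smaller neighborhood of $\overline O$. On that neighborhood $\mp u_\eps<-1+\eps^2<u^O$. Outside it, $u^O>1$. Thus $u_\eps\in\mc O_\pm$, a contradiction. So $S$ has an unstable component in $\Int M$, which has index one and area at most $c$.
\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{prop:essential}}

Put $\mathbb H_\eps(s)=\zeta(s/\sqrt\eps)\,\mathbb H(s/\eps)+(1-\zeta(s/\sqrt\eps))\operatorname{sgn}s$. Take a Morse function $F$ on $M'$ that is positive on $\Int M$ and negative outside $M$. The path $\mathbb H_\eps(F-t)$, $0\le t\le\max F+1$, has bounded energy by the coarea formula, since $\int_{\{F=t\}}|\nabla F|^{-1}$ is bounded when $n+1\ge3$. By Lemma \ref{lem:pass}, $\Int M$ contains minimal hypersurfaces of index one. Let $\mathsf a$ be the infimum of their areas, and let $\mc K$ be the set of those with area $\mathsf a$.

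Consider a sequence of index one hypersurfaces with areas tending to $\mathsf a$. Its limit in Theorem \ref{thm:sharp} is not a component of $\p M$. It is two-sided by Lemma \ref{lem:cores}, and unstable by Lemma \ref{lem:stable}. So the convergence is smooth and the limit has index one. Thus $\mc K$ is nonempty and compact.

Let $\Sigma\subset\Int M$ be any unstable minimal hypersurface, with first eigenfunction $\varphi_1>0$, and write $\Sigma(v)$ for the normal graph of $v$. We claim that for every small $r>0$, and all smooth $v$ sufficiently small in $C^2$,
\begin{equation}\label{eq:nehari}
\max_{|s|\le r}|\Sigma(v+s\varphi_1)|\ge\mathsf a .
\end{equation}
Indeed, the mean curvature vectors of $\Sigma(v\pm\frac r2\varphi_1)$ point strictly away from $\Sigma$. So the region above the lower one and the region below the upper one are cores, once they are trimmed near $\p M$. Compose $\mathbb H_\eps$ with the signed distances to $\Sigma(v+s\varphi_1)$, $|s|\le r$. This gives paths as in Lemma \ref{lem:pass}, with $c$ equal to the left side of \eqref{eq:nehari}, and the claim follows.

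Taking $v$ to be a small multiple of a second eigenfunction in \eqref{eq:nehari}, we see that an unstable minimal hypersurface of area $\mathsf a$ has index one. It therefore belongs to $\mc K$.

Now apply Lemma \ref{lem:family} to $\mc K$. Let $\Sigma\in\mc K$, let $z$ be near $\Phi(\Sigma)$, and write $\Sigma_z=\Sigma(v)$. For small $r$, the penalized area of $\Sigma(v+s\varphi_1)$ is concave for $|s|\le r$ and critical at $s=0$. By \eqref{eq:nehari},
\[
f(z)\ge\max_{|s|\le r}|\Sigma(v+s\varphi_1)|\ge\mathsf a .
\]
If $f(z)=\mathsf a$, then $z$ is a local minimum of $f$. By \eqref{eq:family}, $\Sigma_z$ is then minimal of area $\mathsf a$, and $z=\Phi(\Sigma_z)$. Being close to $\Sigma$, it is unstable, so $z\in\Phi(\mc K)$. Hence the family is essential on a small compact neighborhood of $\Phi(\mc K)$. This contradicts our standing assumption. \qed

\section{Appendix}\label{sec:appendix}

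\subsection{The index of a dense cluster of charges}

\begin{lemma}\label{lem:earnshaw}
For $n\ge2$ and $k\ge0$ there are $M_0\in\mathbb N$ and $c_0>0$ with the following property. Let $x_1,\dots,x_{M_0}$ be distinct points in a closed ball of radius $R$ in $\R^n$. Let $\mc H$ be a symmetric matrix with $n\times n$ blocks $\mc H_{ij}$ such that
\[
\tr\mc H_{ii}\le c_0R^{-n},\qquad|\mc H_{ij}+D^2\Gamma(x_i-x_j)|\le c_0R^{-n}\quad(i\ne j).
\]
Then $\mc H$ has more than $k$ negative eigenvalues.
\end{lemma}

\begin{proof}
Scale so that $R=1$, and suppose the conclusion fails. Let $\mc V\subset\R^{M_0}$ consist of those $a$ for which $a\otimes\R^n$ is orthogonal to the negative eigenspace. Then $\mc V$ has codimension at most $nk$, and $\mc H\ge0$ on $\mc V\otimes\R^n$. Since $D^2\Gamma$ is trace free, for $a\in\mc V$ the nonnegative matrix $\sum a_ia_j\mc H_{ij}$ has trace at most $nM_0c_0|a|^2$. By the Cauchy--Schwarz inequality, if $a,a'\in\mc V$ have disjoint supports and $|\omega|=1$, then
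\begin{equation}\label{eq:CS}
\Big|\sum_{i,j}a_ia'_j\,D^2\Gamma(x_i-x_j)(\omega,\omega)\Big|\le(n+1)M_0c_0\,|a||a'| .
\end{equation}

Let $s=2nk+1$, and let $\lambda<1/4$ be small. A finite set of diameter $D$ has a subset of diameter at most $\lambda D$ that contains a fraction $c(n,\lambda)$ of its points. Some point of the set is at distance at least $D/4$ from that subset. Iterate this, with $M_0$ large. We find points $y_1,\dots,y_{2s}$ among the $x_i$, and numbers $D_1\le2$, $D_{j+1}\le\lambda D_j$, such that
\[
D_j/4\le|y_j-y_l|\le D_j\qquad\text{for }l>j .
\]
The quantity $|x|^nD^2\Gamma(x)(\omega,\omega)$ is a nonzero constant times $n(\omega\cdot x)^2/|x|^2-1$. Avoiding $s$ sets of small measure, we can choose $\omega$ so that its absolute value is at least $c(n,s)$ for each $x=y_{2i-1}-y_{2i}$.

Consider the $s\times s$ matrix $\Pi_{ij}=D^2\Gamma(y_{2i-1}-y_{2j})(\omega,\omega)$, and multiply its $i$-th row by $D_{2i-1}^n$. The entries become bounded, the diagonal entries are bounded away from zero, and the entries below the diagonal are $O(\lambda^n)$. For $\lambda=\lambda(n,s)$ small, it follows that $|\Pi a'|\ge c(n,s)|a'|$ for all $a'$.

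The vectors of $\mc V$ supported on the odd-numbered $y_j$ form a subspace of $\R^s$ of dimension at least $s-nk>s/2$. So do those supported on the even-numbered $y_j$. Hence there is $a'\ne0$ in the second subspace with $a=\Pi a'$ in the first. The left side of \eqref{eq:CS} is then $|a|^2\ge c(n,s)|a||a'|$. This is a contradiction for small $c_0$.
\end{proof}

\subsection{The Jacobi operator on a long catenoid}\label{sec:catenoid}

The unit catenoid is $X(s,\omega)=(r(s)\omega,t(s))$, $\omega\in S^{n-1}$, where $r^{n-1}=\cosh((n-1)s)$, $t'=r^{2-n}$ and $t(0)=0$. Its metric is $r^2(ds^2+d\omega^2)$, its unit normal is $(-r^{1-n}\omega,\tanh((n-1)s))$, and
\[
r^2J\varphi=r^{2-n}(r^{n-2}\varphi_s)_s+\Delta_\omega\varphi+n(n-1)r^{2-2n}\varphi .
\]
Put $\mathbf Z=r\,\zeta(r/r_1)\,\omega$, where $r_1$ lies in a compact subset of $(1,\infty)$. H\"older norms below refer to the cylinder metric $ds^2+d\omega^2$.

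\begin{lemma}\label{lem:catenoid}
For large $S$, the problem
\[
-J\varphi-\lambda\cdot\mathbf Z=F\ \text{ on }\{|s|\le S\},\qquad\varphi=0\ \text{ on }\{|s|=S\},\qquad\int\varphi\,\mathbf Z=\mathbf b
\]
has a unique solution $(\varphi,\lambda)$, and
\[
\|r^{(n-2)/2}\varphi\|_{C^{2,1/2}}+|\lambda|\le CS^C\big(\|r^{(n+2)/2}F\|_{C^{0,1/2}}+|\mathbf b|\big).
\]
\end{lemma}

\begin{proof}
Split $\varphi$ and $F$ into their spherical means and the remainders.

For the means, $\mathbf Z$ plays no role. Vertical translation and dilation give the Jacobi fields $\varphi_a=\tanh((n-1)s)$ and $\varphi_b=t\varphi_a-r^{2-n}$. The number $T=\varphi_b(S)/\varphi_a(S)$ lies in $[1/C,CS]$. The solution $\varphi_+=(T-t)\varphi_a+r^{2-n}$ vanishes at $S$. It is bounded by $CS$ everywhere, and by $CSr^{2-n}$ for $s\ge0$. Its Wronskian with $\varphi_+(-s)$, weighted by $r^{n-2}$, has absolute value $2(n-1)T$. So the Dirichlet Green function exists and is bounded by $CS^2(r(s)r(s'))^{-(n-2)/2}$. This gives the weighted supremum bound for the means.

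For functions with zero spherical means, use the Jacobi fields $r^{1-n}\omega_j$ to write
\[
-\int\varphi J\varphi=\int r^{n-2}\Big(r^{2-2n}\big|(r^{n-1}\varphi)_s\big|^2+|\nabla_\omega\varphi|^2-(n-1)\varphi^2\Big)\,ds\,d\omega\ \ge0 .
\]
On the complete catenoid, the kernel of this form is spanned by the $r^{1-n}\omega_j$. These pair nondegenerately with the components of $\mathbf Z$. The form is a compact perturbation of $\int|\nabla\varphi|^2$, which controls $\int r^{-2}\varphi^2$ on this space. Hence it is coercive on $\{\int\varphi\,\mathbf Z=0\}$, with a constant independent of $S$.

Subtract a combination of the components of $\mathbf Z$ to reduce to $\mathbf b=0$. The Lax--Milgram theorem gives a unique solution, with
\[
\|r^{(n-2)/2}\varphi\|_{L^2(ds\,d\omega)}\le C\sqrt S\,\sup|r^{(n+2)/2}F| .
\]
Testing the equation against $\mathbf Z$ bounds $\lambda$. Schauder estimates on cylinders of unit length complete the proof.
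\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} A. Butscher and F. Pacard, \emph{Doubling constant mean curvature tori in $S^3$}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 5 (2006).

\bibitem{CS} A. C.-P. Chu and D. Stern, \emph{Minimal surface doublings and electrostatics for Schr\"odinger operators}, arXiv:2509.18630.

\bibitem{Dey} A. Dey, \emph{Existence of multiple closed CMC hypersurfaces with small mean curvature}, arXiv:1910.00989.

\bibitem{GL} F. Gaia and X. Li, \emph{Existence of constant mean curvature surfaces with controlled topology in 3-manifolds}, arXiv:2602.16635.

\bibitem{Galdi} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}, 2nd ed., Springer, 2011.

\bibitem{Gaspar} P. Gaspar, \emph{The second inner variation of energy and the Morse index of limit interfaces}, J. Geom. Anal. 30 (2020).

\bibitem{GM} P. Gaspar and J. Marx-Kuo, \emph{Infinitely many surfaces with prescribed mean curvature in the presence of a strictly stable minimal surface}, arXiv:2502.07098.

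\bibitem{Guaraco} M. A. M. Guaraco, \emph{Min-max for phase transitions and the existence of embedded minimal hypersurfaces}, J. Differential Geom. 108 (2018).

\bibitem{HT} J. Hutchinson and Y. Tonegawa, \emph{Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory}, Calc. Var. Partial Differential Equations 10 (2000).

\bibitem{IMN} K. Irie, F. C. Marques and A. Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. 187 (2018).

\bibitem{KM} N. Kapouleas and P. McGrath, \emph{Generalizing the linearized doubling approach, I}, Camb. J. Math. 11 (2023).

\bibitem{KY} N. Kapouleas and S.-D. Yang, \emph{Minimal surfaces in the three-sphere by doubling the Clifford torus}, Amer. J. Math. 132 (2010).

\bibitem{LU} O. A. Ladyzhenskaya and N. N. Ural'tseva, \emph{Linear and Quasilinear Elliptic Equations}, Academic Press, 1968.

\bibitem{Lewin} M. Lewin, \emph{Coulomb and Riesz gases: the known and the unknown}, arXiv:2202.09240.

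\bibitem{LS} Z. Liu and J. Sun, \emph{Invariant sets of descending flow in critical point theory with applications to nonlinear differential equations}, J. Differential Equations 172 (2001).

\bibitem{MN} F. C. Marques and A. Neves, \emph{Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. 209 (2017).

\bibitem{MR} L. Mazet and H. Rosenberg, \emph{Minimal hypersurfaces of least area}, J. Differential Geom. 106 (2017).

\bibitem{Maz} L. Mazurowski, \emph{CMC doublings of minimal surfaces via min-max}, arXiv:2010.01094.

\bibitem{MZ} L. Mazurowski and X. Zhou, \emph{An alternative for constant mean curvature hypersurfaces}, arXiv:2408.13864.

\bibitem{PS} F. Pacard and T. Sun, \emph{Doubling construction for CMC hypersurfaces in Riemannian manifolds}, preprint.

\bibitem{PX} F. Pacard and X. Xu, \emph{Constant mean curvature spheres in Riemannian manifolds}, Manuscripta Math. 128 (2009).

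\bibitem{Ritore} M. Ritor\'e, \emph{Examples of constant mean curvature surfaces obtained from harmonic maps to the two sphere}, Math. Z. 226 (1997).

\bibitem{RNS} S. Rota Nodari and S. Serfaty, \emph{Renormalized energy equidistribution and local charge balance in 2D Coulomb systems}, arXiv:1307.3363.

\bibitem{SS} E. Sandier and S. Serfaty, \emph{Limiting vorticities for the Ginzburg--Landau equations}, Duke Math. J. 117 (2003).

\bibitem{SchS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981).

\bibitem{Sharp} B. Sharp, \emph{Compactness of minimal hypersurfaces with bounded index}, J. Differential Geom. 106 (2017).

\bibitem{SongYau} A. Song, \emph{Existence of infinitely many minimal hypersurfaces in closed manifolds}, Ann. of Math. 197 (2023).

\bibitem{SongDich} A. Song, \emph{A dichotomy for minimal hypersurfaces in manifolds thick at infinity}, arXiv:1902.06767.

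\bibitem{Talipov} T. Talipov, \emph{Equivalence of Almgren--Pitts and phase-transition half-volume spectra}, arXiv:2604.01091.

\bibitem{TW} Y. Tonegawa and N. Wickramasekera, \emph{Stable phase interfaces in the van der Waals--Cahn--Hilliard theory}, J. Reine Angew. Math. 668 (2012).

\bibitem{ZhouICM} X. Zhou, \emph{Mean curvature and variational theory}, Proceedings of the International Congress of Mathematicians 2022.

\bibitem{ZZ1} X. Zhou and J. J. Zhu, \emph{Min-max theory for constant mean curvature hypersurfaces}, Invent. Math. 218 (2019).

\bibitem{ZZ2} X. Zhou and J. J. Zhu, \emph{Existence of hypersurfaces with prescribed mean curvature I: generic min-max}, Camb. J. Math. 8 (2020).

\end{thebibliography}

\end{document}
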